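# Gaussian optimality under a Fisher information constraint, and capacity regions of weak Gaussian interference channels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the entire capacity region of the two-user Gaussian interference channel on an explicit set of weak-interference parameters with nonempty interior. The set contains every Z-interference channel with $0<|a|<1$ and $P_2\ge7(1+a^2P_1)$. It also contains every two-sided channel with signal-to-noise ratios at least $16$ and interference-to-noise ratios at most $1/2$. For every weak Z-channel we determine the part of the region in which the interfered user has rate at least $1.5$ bits. Gaussian superposition coding is optimal in all these cases. The converse rests on a new dimension-free inequality: at signal-to-noise ratio at least $7$, Gaussian noise has the largest capacity among all additive noises of given Fisher information.

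## 1. Introduction

Logarithms are natural, and $C(x)=\frac12\log(1+x)$. We write $h$ for differential entropy and $J(X)=\mathbb E|\nabla\log p(X)|^2$ for the Fisher information of a random vector with density $p$.

The Gaussian interference channel is
$$
Y_1=X_1+bX_2+Z_1,\qquad Y_2=aX_1+X_2+Z_2,
$$
with standard Gaussian noises and average power constraints $P_1,P_2>0$. Receiver $i$ wants the message of transmitter $i$. Let $\mathcal C$ be the capacity region for vanishing average error probability. The case $b=0$ is the Z-interference channel.

### 1.1 Previous results

Liu, Courtade, Cuff and Verdú [1] used the doubling argument of Lieb and Geng–Nair [2] to prove Gaussian optimality in entropic Brascamp–Lieb inequalities, and thereby to evaluate Gaussian rate regions. The interference channel is the central problem that has resisted this approach. It requires a sharp upper bound on the entropy of a sum of two independent vectors, both of unknown law.

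The region $\mathcal C$ is known under strong interference, $|a|,|b|\ge1$ [3, 4]. When $0<|a|<1$, the best results are the following.

- The Han–Kobayashi scheme [3] is within half a bit per real dimension of capacity [5].
- The sum capacity is known for the Z-channel [6, 7] and in the noisy-interference regime [8, 9, 10].
- The corner points are known. Costa's corner was settled by Polyanskiy and Wu [11].
- There are stronger outer bounds for the Z-channel [12, 13], which do not determine its region.

The exact results give isolated Pareto-optimal points. To my knowledge, the whole region had not been established for any channel with $0<|a|<1$. The preprint [14] announces a general Gaussian-signalling description of Gaussian multiuser capacity regions; I have not verified that claim and do not use it.

Costa, Nair, Ng and Wang [15] conjectured a Gaussian extremal inequality that would have solved the Z-channel. J. Liu [16] disproved it for some parameters and proved local optimality of Gaussians for others. He isolated the problem
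$$
\sup\{h(X+Y)-h(X)-\tfrac12J(X):\ X,Y\text{ independent},\ \mathbb EY^2\le L\}\tag{1}
$$
as representing much of the remaining difficulty.

### 1.2 New results

**Theorem 1.** Let $X,Y$ be independent random vectors in $\mathbb R^n$ with finite second moments. Suppose $J(X)\le nj$, $\mathbb E|Y|^2\le nP$ and $jP\ge7$. Then
$$
h(X+Y)-h(X)\le\frac n2\log(1+jP).\tag{2}
$$
Equality holds for $X\sim\mathcal N(0,j^{-1}I)$ and $Y\sim\mathcal N(0,PI)$.

For Gaussian $Y$, inequality (2) follows from Costa's concavity of entropy power [17]. Here both laws are arbitrary.

Some threshold is necessary. Take $X,Y$ Gaussian, and concentrate the Fisher information and the power on a fraction $\theta$ of the coordinates. The left side of (2) can then approach $\frac{\theta n}2\log(1+jP/\theta^2)$. For large $n$ and $\theta$ near $1$, this violates (2) whenever $0<jP<3.92\ldots$, the positive root of $\log(1+s)=2s/(1+s)$.

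For the channel, put $c=1+b^2P_2$. For $K\in[0,P_1]$ define
$$
r_1(K)=C\Big(\frac Kc\Big)+C\Big(\frac{a^2(P_1-K)}{1+a^2K+P_2}\Big),\qquad
r_2(K)=C\Big(\frac{P_2}{1+a^2K}\Big).
$$
With $v=1+a^2K$, let $\mathrm H(K)$ denote the conditions
$$
P_2\ge7v,\qquad a^2c^2+b^2v<1,
$$
$$
a^2b^2(K+c)P_2^2\le(1-a^2c)(P_2-7v)(1-a^2c^2-b^2v).
$$
Note that $\mathrm H(K)$ implies $\mathrm H(K')$ for $0\le K'\le K$.

**Theorem 2.** Suppose $a\ne0$ and $\mathrm H(K)$ holds. Then $(r_1(K),r_2(K))\in\mathcal C$. Moreover, every $(R_1,R_2)\in\mathcal C$ with $R_2\ge r_2(K)$ satisfies
$$
R_1+R_2\le r_1(K)+r_2(K).
$$

Let
$$
\mathcal R=\bigcup_{0\le K\le P_1}[0,r_1(K)]\times[0,r_2(K)].
$$
Let $\mathcal R'$ and $\mathrm H'$ be the region and conditions obtained by exchanging the roles of the users.

**Theorem 3 (capacity regions).**

1. Let $0<|a|<1$, and let either $b=0$ or $|ab|\ge1$. Then $\mathcal C$ and $\mathcal R$ coincide in the half-plane $R_2\ge\frac12\log8$, that is, above $1.5$ bits. If $P_2\ge7(1+a^2P_1)$, then $\mathcal C=\mathcal R$.
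2. Let $ab\ne0$. If $\mathrm H(P_1)$ and $\mathrm H'(P_2)$ hold, then $\mathcal C=\mathcal R\cup\mathcal R'$. These conditions hold whenever
$$
P_1,P_2\ge16,\qquad a^2P_1\le\tfrac12,\qquad b^2P_2\le\tfrac12.
$$
They also hold for all sufficiently large $P_1,P_2$ if the interference powers $a^2P_1$ and $b^2P_2$ are fixed with product less than $1$.

If $a\neq 0$ and the inequalities in $\mathrm H(0)$ are strict, Theorem 2 also gives the exact slope at Costa's corner:
$$
-\frac{dR_1}{dR_2}=1+\frac{(1-a^2c)(1+P_2)}{a^2cP_2}.
$$
This covers every weak Z-channel with $P_2>7$. We also show that Gaussians solve (1) for all $L\ge8$.

I do not determine $\mathcal C$ outside the stated ranges. The best threshold in Theorem 1 lies between $3.92$ and $7$ and remains open.

### 1.3 Method

For any side information $U$ about $X$,
$$
h(X+Y)-h(X)\le h(X+Y|U)-h(X|U).
$$
We construct a $U$ that leaves $X$ with large conditional entropy and small conditional variance. This $U$ must reveal the large-scale structure of $X$. It must also reveal nothing when $X$ is standard Gaussian, so that the bound is exact.

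We first run the Langevin diffusion of $X$ for a fixed time. We then run the Hamiltonian flow of $X$ for time $\pi/2$ with a fresh Gaussian momentum. This is one step of Hamiltonian Monte Carlo [18], and it erases a standard Gaussian exactly. Every resulting error is an integral against a single spectral measure, which reduces the proof to an inequality in one real variable.

## 2. An entropy bound along the Langevin diffusion

Throughout, $Z$ is a standard Gaussian vector independent of the other variables. Call $X$ *regular* if $X=X^\circ+\sqrt\epsilon Z$, where $X^\circ$ is bounded and centered and $\epsilon>0$. Let $p$ be its density, and put
$$
w(x)=-\nabla\log p(x)=\epsilon^{-1}\big(x-\mathbb E[X^\circ|X=x]\big).
$$
All derivatives of $w$ of positive order are bounded. The diffusion
$$
dX_t=-w(X_t)\,dt+\sqrt2\,dB_t,\qquad X_0=X,
$$
is stationary and reversible. Its semigroup is $T_t=e^{-t\mathcal L}$, where $\mathcal L=-\Delta+w\cdot\nabla$.

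We let $\mathcal L$ act componentwise on $L^2(p;\mathbb R^n)$. It is self-adjoint and nonnegative, its kernel consists of the constants, and
$$
\langle f,\mathcal Lg\rangle=\mathbb E\operatorname{tr}(\nabla f\,\nabla g^{\mathsf T}).
$$
The identity map, written $x$, is orthogonal to the kernel and satisfies $\mathcal Lx=w$.

Let $\sigma(d\lambda)$ be $\lambda$ times the spectral measure of $x$ for $\mathcal L$. It is a positive measure on $(0,\infty)$, and
$$
\int d\sigma=\langle x,\mathcal Lx\rangle=n,\qquad\int\lambda\,d\sigma=\|w\|^2=J(X).\tag{3}
$$
We say that $f=\varphi(\mathcal L)x$ has *multiplier* $\varphi$. For bounded $\varphi$, the spectral theorem gives
$$
\mathbb E|f|^2=\int\frac{\varphi^2}\lambda\,d\sigma,\qquad
\mathbb E\|\nabla f\|_{\rm HS}^2=\int\varphi^2\,d\sigma,\qquad
\mathbb E\operatorname{div}f=\int\varphi\,d\sigma.\tag{4}
$$
The first formula also holds when $\varphi$ grows linearly.

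**Lemma 4.** For regular $X$ and $t>0$,
$$
h(X_0|X_t)=h(X_t|X_0)\ge\frac12\int\log\Big(2\pi e\,\frac{1-e^{-2\lambda t}}\lambda\Big)\,d\sigma(\lambda).
$$

*Proof.* The equality follows from stationarity.

First consider a small time $s$. By Girsanov's theorem and data processing, the relative entropy of the law of $X_s$ given $X_0$, with respect to $\mathcal N(X_0,2sI)$, has mean at most $sJ(X)/4$. Also,
$$
\mathbb E|X_s-X_0|^2=2\int\frac{1-e^{-\lambda s}}\lambda\,d\sigma=2ns+O(s^2).
$$
Therefore
$$
h(X_s|X_0)\ge\frac n2\log(4\pi es)-O(s).\tag{5}
$$

Let $k_r(x,x')$ be the density of $(X_0,X_r)$ with respect to $p\otimes p$, and put $\zeta_r=\nabla_{x'}\log k_r(X_0,X_r)$. The de Bruijn identity for a reversible diffusion [19, §5.2], averaged over the starting point, states that
$$
h(X_t|X_0)-h(X_s|X_0)=I(X_0;X_s)-I(X_0;X_t)=\int_s^t\mathbb E|\zeta_r|^2\,dr.\tag{6}
$$

Fix $r$ with $\mathbb E|\zeta_r|^2<\infty$. Integration by parts gives $\mathbb E[\zeta_r|X_0]=T_rw(X_0)$. Differentiating $\int k_r(x,x')p(x)\,dx=1$ gives $\mathbb E[\zeta_r|X_r]=0$. Now apply $|\zeta|^2\ge2\zeta\cdot z-|z|^2$ with $z=f(X_0)-T_rf(X_r)$. For every $f\in L^2(p;\mathbb R^n)$ this yields
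$$
\mathbb E|\zeta_r|^2\ge2\langle T_rw,f\rangle-\langle f,(1-T_{2r})f\rangle.
$$
Choose $f$ with the bounded multiplier $\lambda e^{-\lambda r}/(1-e^{-2\lambda r})$. Then
$$
\mathbb E|\zeta_r|^2\ge\int\frac{\lambda e^{-2\lambda r}}{1-e^{-2\lambda r}}\,d\sigma.
$$
Integrate over $r\in[s,t]$ and use $1-e^{-2\lambda s}\le2\lambda s$. The quantity in (6) is then at least
$$
\frac12\int\log\frac{1-e^{-2\lambda t}}{2\lambda s}\,d\sigma.
$$
Add (5) and let $s\to0$. ∎

## 3. Construction of the side information

**Proposition 5.** Let $X$ be regular. There are a random vector $U$, jointly distributed with $X$, and a map $y$ with the following property. If
$$
h(X|U)=\frac n2\log(2\pi eN),\qquad\mathbb E|X-y(U)|^2=nD,
$$
then
$$
\log N\ge\frac{D-1}8+\frac78\Big(1-\frac{J(X)}n\Big).\tag{7}
$$

*Proof.*

**Step 1: definitions.** Let $Q_0=X_4$, the diffusion at time $4$. Let $V_0$ be an independent standard Gaussian vector. Solve Hamilton's equations
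$$
\dot Q_s=V_s,\qquad\dot V_s=-w(Q_s).
$$
Since $w$ is smooth and Lipschitz, this is a global flow of diffeomorphisms. It preserves volume and the energy $-\log p(q)+|v|^2/2$. Hence, for every $s$, we have $Q_s\sim p$, and $V_s$ is standard Gaussian and independent of $Q_s$. Set
$$
U=Q_{\pi/2},\qquad V=V_{\pi/2}.
$$

Put $\rho=e^{-4}$, and define the following functions of $\lambda$:
$$
u=e^{-4\lambda},\qquad\chi=\mathbf 1_{\{\lambda\ge1/2\}},\qquad m=(1-\chi\lambda)u,
$$
$$
\kappa=(\chi\lambda u-\rho)^2+\lambda(\chi u-\rho)^2.
$$
Let $F$, $g$ and $y$ have multipliers $\chi\lambda$, $\chi\lambda u$ and $m$, respectively. Thus $g=T_4F$ and $T_4x=g+y$. By (4),
$$
\varepsilon^2:=\mathbb E\|\nabla g-\rho I\|_{\rm HS}^2+\mathbb E|g-\rho w|^2=\int\kappa\,d\sigma,
$$
$$
\eta^2:=\mathbb E\|\nabla y\|_{\rm HS}^2=\int m^2\,d\sigma.
$$

For $f$ in the Sobolev space $H^1(p)$, we have $f(Q_s)-f(Q_0)=\int_0^s\nabla f(Q_r)V_r\,dr$ in $L^2$. This is clear for smooth compactly supported $f$, and it extends by density and stationarity. In particular it applies to $g$ and $y$.

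**Step 2: an approximate rotation.** Put $z_s=g(Q_s)+i\rho V_s$. Then
$$
\dot z_s+iz_s=(\nabla g(Q_s)-\rho I)V_s+i(g-\rho w)(Q_s).
$$
The right side has $L^2$ norm $\varepsilon$, so
$$
\|e^{is}z_s-z_0\|_2\le s\varepsilon.\tag{8}
$$
At $s=\pi/2$ this reads
$$
\mathbb E|\rho V+g(Q_0)|^2+\mathbb E|g(U)-\rho V_0|^2\le\frac{\pi^2}4\varepsilon^2.
$$
The reversed path $(Q_{\pi/2-s},-V_{\pi/2-s})$ solves the same equations with the same initial law. Hence $(Q_0,V)$ and $(U,-V_0)$ have the same law, and the two terms on the left are equal. Thus
$$
\mathbb E|\rho V+g(Q_0)|^2\le\frac{\pi^2}8\varepsilon^2.\tag{9}
$$

**Step 3: the conditional entropy.** Since the flow is a bijection,
$$
I(X;Q_0)=I(X;Q_0,V_0)=I(X;U)+I(X;V|U).
$$
The vector $V$ is standard Gaussian and independent of $U$. Therefore
$$
\begin{aligned}
h(X|U)&=h(X|Q_0)+h(V)-h(V|X,U)\\
&\ge h(X|Q_0)-\frac n2\log\frac{\mathbb E|V+\rho F(X)|^2}n.
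\end{aligned}\tag{10}
$$
By reversibility, $\mathbb E[F(X)|Q_0,V_0]=g(Q_0)$. Expanding the squares and using (4) and (9),
$$
\begin{aligned}
\mathbb E|V+\rho F(X)|^2
&=n(1-\rho^2)+\rho^2\mathbb E|F|^2-\mathbb E|g|^2+\mathbb E|\rho V+g(Q_0)|^2\\
&\le n(1-\rho^2)+\int\Big[\chi\lambda(\rho^2-u^2)+\frac{\pi^2}8\kappa\Big]d\sigma.
\end{aligned}
$$
Insert this and Lemma 4 into (10), and use $\log(1+z)\le z$. We obtain $-n\log N\le\int A\,d\sigma$, where
$$
A(\lambda)=\log\frac{\lambda(1-\rho^2)}{1-u^2}+\frac{\chi\lambda(\rho^2-u^2)+\frac{\pi^2}8\kappa}{1-\rho^2}.
$$

**Step 4: the mean square error.** Let
$$
\Theta=y(U)-y(Q_0)=\int_0^{\pi/2}\nabla y(Q_s)V_s\,ds.
$$
Then $\mathbb E|\Theta|^2\le\frac{\pi^2}4\eta^2$. Since $\mathbb E[X|Q_0,V_0]=(g+y)(Q_0)$,
$$
nD=\int\frac{1-u^2}\lambda\,d\sigma+\mathbb E|g(Q_0)-\Theta|^2.
$$
The real part of (8) gives
$$
g(Q_0)=\cos s\;g(Q_s)-\rho\sin s\;V_s+E_s,\qquad\|E_s\|_2\le s\varepsilon.
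$$
Take the inner product with $\nabla y(Q_s)V_s$. By the independence of $Q_s$ and $V_s$,
$$
\mathbb E\big[g(Q_0)\cdot\nabla y(Q_s)V_s\big]\ge-\rho\sin s\;\mathbb E\operatorname{div}y-s\varepsilon\eta.
$$
Integrating over $s$ gives
$$
-2\,\mathbb E[g(Q_0)\cdot\Theta]\le2\rho\int m\,d\sigma+\frac{\pi^2}4\varepsilon\eta.
$$
Finally, $\varepsilon\eta\le\eta^2/24+6\varepsilon^2$. Hence $nD\le\int B\,d\sigma$, where
$$
B(\lambda)=\frac{1-u^2}\lambda+\chi\lambda u^2+2\rho m+\frac{\pi^2}4\Big(\frac{25}{24}m^2+6\kappa\Big).
$$

**Step 5: conclusion.** Integrate the inequality of Lemma 6 below against $\sigma$. By (3),
$$
-n\log N+\frac{nD}8\le\frac{7J(X)-6n}8,
$$
which is (7). ∎

**Lemma 6.** For every $\lambda>0$,
$$
A(\lambda)+\frac{B(\lambda)}8\le\frac{7\lambda-6}8.
$$

*Proof.* We have $\rho<0.01832$ and $\rho^2<0.000336$. In $A+B/8$, the coefficients of $m^2$ and $\kappa$ are
$$
\frac{25\pi^2}{768}<0.322,\qquad\frac{\pi^2}{8(1-\rho^2)}+\frac{3\pi^2}{16}<3.09.
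$$

**The range $0<\lambda<1/2$.** Here $m=u$ and $\kappa\le1.5\rho^2$. Put
$$
s=8\lambda\in(0,4),\qquad r(s)=\frac s{1-e^{-s}},\qquad\psi(s)=\log r-1+\frac1r.
$$
Since $\rho/4+3.09\cdot1.5\rho^2<0.007$,
$$
A+B/8\le\psi(s)+1-\log8+0.322e^{-s}+0.007.
$$
Since $\log8-7/4>0.329$, it suffices to show that
$$
\psi(s)\le\ell(s):=0.32(1-e^{-s})+\frac{7s}{64}.
$$
The function $r$ is increasing and convex, with $r(0)=1$. The function $\ell$ is increasing and concave, with $\ell(0)=0$. Because $d\psi/dr=(r-1)/r^2\in[0,1/4]$, the function $\psi$ is increasing and $\psi\le(r-1)/4$.

At $s=3.5$ we have $(r-1)/4<0.66$ and $\ell>0.69$. By convexity, $(r-1)/4\le\ell$ on $[0,3.5]$. On $[3.5,4]$ we have $\psi\le\psi(4)<0.66<\ell$.

**Reduction for $\lambda\ge1/2$.** The first three terms of $B$ sum to
$$
\frac1\lambda+2u(\lambda-1)(u-\rho)-\frac{u^2(\lambda-1)^2}\lambda\le\frac1\lambda.
$$
Put $d=(u^2-\rho^2)/(1-\rho^2)$, so that $|d|<0.02$. Apart from its $\kappa$ term, $A$ equals
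$$
\log\lambda-\log(1-d)-\lambda d\le\log\lambda+(1-\lambda)d+d^2.
$$
It therefore suffices to prove
$$
(1-\lambda)d+d^2+0.322m^2+3.09\kappa\le\lambda-1-\log\lambda-\frac{(\lambda-1)^2}{8\lambda}.\tag{11}
$$

**The range $1/2\le\lambda\le1$.** Put $z=1-\lambda$. Convexity of $u$ and $u^2$ gives
$$
0\le u-\rho\le2(e^{-2}-e^{-4})z\le0.235z,\qquad0\le d\le2e^{-4}z\le0.037z.
$$
On this interval, $|(\lambda u)'|\le e^{-2}$ and $u\le e^{-2}$. Hence $|\lambda u-\rho|$ and $|m|$ are at most $0.136z$, and $\kappa\le0.074z^2$. The left side of (11) is therefore at most $0.28z^2$. Since $1/\lambda\le1+2z$, the right side is at least
$$
\frac{z^2}2+\frac{z^3}3-\frac{z^2(1+2z)}8\ge\frac38z^2.
$$

**The range $\lambda\ge1$.** Put $z=\lambda-1$. From $1-e^{-t}\le2t/(2+t)$ and $\lambda e^{-4z}\le1$, we get
$$
0\le\rho-\lambda u\le\rho-u\le\frac{4\rho z}\lambda.
$$
Consequently
$$
\kappa\le\frac{32\rho^2z^2}\lambda,\qquad|d|\le\frac{8.01\rho^2z}\lambda,\qquad m^2=\rho^2z^2e^{-8z}\le\frac{\rho^2z^2}\lambda.
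$$
The left side of (11) is at most $108\rho^2z^2/\lambda\le0.04z^2/\lambda$. The right side is at least $3z^2/(8\lambda)$, because $z-\log(1+z)\ge z^2/(2\lambda)$. ∎

## 4. The entropy inequality, with a remainder

For two-sided channels we also need to know that near-equality in (2) forces $Y$ to look Gaussian after smoothing.

**Proposition 7.** Let $X$ be regular with $J(X)\le n$. Let $Y$ be centered and independent of $X$, with $\mathbb E|Y|^2\le nL$ and $L\ge7$. Put
$$
\Gamma=C(L)-\frac{h(X+Y)-h(X)}n.
$$
Then
$$
\Gamma\ge\frac7{16}\Big(1-\frac{J(X)}n\Big)\ge0.\tag{12}
$$
If $L>7$ and $M>1$, then also
$$
\frac12\log\big(2\pi e(L+M)\big)-\frac{h(Y+\sqrt MZ)}n\le\frac{L(1+L)}{(L-7)(M-1)}\,\Gamma.\tag{13}
$$

*Proof.* Take $U$ from Proposition 5, with $(X,U)$ independent of $Y$, and put $\xi=X-y(U)$. The maximum entropy bound gives $N\le D$. Thus (7) gives $\log D\ge(D-1)/8$, which forces $D\ge1$.

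By independence,
$$
h(X+Y)-h(X)=I(Y;X+Y)\le I(Y;X+Y|U)\le h(\xi+Y)-h(X|U).
$$
Write $\gamma_s=\mathcal N(0,sI)$, $\mathbb E|Y|^2=nL'$ and $\mathrm{KL}(\xi+Y\|\gamma_{1+L})=n\Delta$. Then
$$
\frac{h(\xi+Y)}n=\frac12\log\big(2\pi e(1+L)\big)+\frac{(D-1)-(L-L')}{2(1+L)}-\Delta.
$$
Combining these formulas with (7),
$$
2\Gamma\ge\frac78\Big(1-\frac{J(X)}n\Big)+\frac{(L-7)(D-1)}{8(1+L)}+2\Delta+\frac{L-L'}{1+L}.\tag{14}
$$
Every term on the right is nonnegative. This proves (12).

For (13) we use transport inequalities, in the spirit of [11]. Talagrand's inequality [20] states that $W_2^2(\mu,\gamma_s)\le2s\,\mathrm{KL}(\mu\|\gamma_s)$, where $W_2$ is the quadratic Wasserstein distance. Since $h(\xi)\ge h(X|U)$, inequality (7) gives
$$
\frac2n\mathrm{KL}(\xi\|\gamma_1)\le D-1-\log N\le\frac78(D-1).
$$
Adding the independent vector $Y$ does not increase $W_2$. The triangle inequality, followed by Cauchy–Schwarz, now gives
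$$
\begin{aligned}
\frac1nW_2^2(Z+Y,\gamma_{1+L})
&\le\Big(\sqrt{\tfrac78(D-1)}+\sqrt{2(1+L)\Delta}\Big)^2\\
&\le\frac{L(1+L)}{L-7}\Big[\frac{(L-7)(D-1)}{8(1+L)}+2\Delta\Big].
\end{aligned}\tag{15}
$$
Joint convexity of relative entropy gives $\mathrm{KL}(\mu*\gamma_s\|\nu*\gamma_s)\le W_2^2(\mu,\nu)/(2s)$. Take $s=M-1$. Twice the left side of (13) equals
$$
\frac2n\mathrm{KL}(Y+\sqrt MZ\|\gamma_{L+M})+\frac{L-L'}{L+M},
$$
and is therefore at most
$$
\frac{n^{-1}W_2^2(Z+Y,\gamma_{1+L})+L-L'}{M-1}.
$$
Now (13) follows from (14) and (15). ∎

**Proof of Theorem 1.** For regular $X$, center $Y$ and apply (12) to $\sqrt j\,X$ and $\sqrt j\,Y$.

For general $X$, let $X^R$ have the law of $X$ conditioned on $|X|\le R$. Up to translation, $X^R+\sqrt\epsilon Z$ is regular. Its density $p_R$ and the gradient $\nabla p_R$ converge pointwise, as $R\to\infty$, to those of $X+\sqrt\epsilon Z$. By Cauchy–Schwarz,
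$$
\frac{|\nabla p_R(x)|^2}{p_R(x)}\le\frac{\mathbb E\big[|x-X|^2\gamma_\epsilon(x-X)\big]}{\epsilon^2\,\mathbb P(|X|\le R)},
$$
where $\gamma_\epsilon$ also denotes the Gaussian density. Dominated convergence gives
$$
J(X^R+\sqrt\epsilon Z)\to J(X+\sqrt\epsilon Z)\le J(X).
$$
Hence, for each $j'>j$ and all large $R$,
$$
I(Y;X^R+\sqrt\epsilon Z+Y)\le nC(j'P).
$$
Mutual information is lower semicontinuous under weak convergence. Let $R\to\infty$, then $\epsilon\to0$, and then $j'\downarrow j$. ∎

**Liu's problem (1).** Let $L\ge8$ and $J=J(X)$. If $JL\ge7$, Theorem 1 bounds the objective by $C(JL)-J/2$. If $JL<7$, then (12), rescaled and extended by the same approximation, bounds it by
$$
C(7)-\frac{7-JL}{16}-\frac J2.
$$
This expression is nondecreasing in $J$, so it is at most its value at $JL=7$. The supremum in (1) is therefore attained by Gaussians, with $J=1-1/L$.

## 5. The capacity theorems

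### Proof of Theorem 2

Put $\alpha=a^2>0$, $\beta=b^2$ and $\tau=1-\alpha c^2$. Condition $\mathrm H(K)$ gives $\tau>\beta v\ge0$ and $\alpha c<1$. Let $r=r_1+r_2$. Then
$$
r(k)=C(\alpha P_1+P_2)+\frac12\log\frac{c+k}{c(1+\alpha k)},
$$
and
$$
2r'(k)=\frac{1-\alpha c}{(c+k)(1+\alpha k)}>0,\qquad
-2r_2'(k)=\frac{\alpha P_2}{(1+\alpha k)(1+\alpha k+P_2)}.\tag{16}
$$

**Achievability.** We use a special case of the Han–Kobayashi scheme with independent Gaussian codebooks. User 1 superposes a common codeword of power $P_1-K$ and a private codeword of power $K$.

Receiver 2 decodes the common codeword at rate $C\big(\alpha(P_1-K)/(1+\alpha K+P_2)\big)$. It subtracts that codeword and decodes its own at rate $r_2(K)$.

Receiver 1 treats $X_2$ as noise. It can decode the common codeword because $c\le(1+P_2)/\alpha$. It then decodes the private codeword at rate $C(K/c)$.

**Converse.** Take a sequence of codes achieving $(R_1,R_2)$, where $R_2\ge r_2(K)$. At blocklength $n$, the codewords $X_1,X_2$ are independent and take finitely many values. Fano's inequality gives
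$$
nR_i\le I(X_i;Y_i)+o(n).
$$
Centering the codewords preserves these mutual informations and the bounds $\mathbb E|X_i|^2\le nP_i$. So we assume they are centered.

The vector $S=aX_1+Z_2$ is regular, and its negative score is $\mathbb E[Z_2|S]$. Hence
$$
\mathbb E|Z_2-\mathbb E[Z_2|S]|^2=n-J(S).
$$
In particular $J(S)\le n$. The Cramér–Rao inequality gives $J(S)\ge n/(1+\alpha P_1)$. We may thus write
$$
J(S)=\frac n{1+\alpha k_n},\qquad k_n\in[0,P_1].
$$
Pass to a subsequence along which $k_n\to k$.

*Step 1: a sum-rate bound.* We use a genie with correlated noise, as in [8, 9, 10]. The quantities $I(X_i;Y_i)$ do not depend on the joint law of the two noises. So we may take
$$
Z_1=acZ_2+\sqrt\tau Z.
$$
Then
$$
I(X_1;Y_1)\le I(X_1;Y_1,S)=h(S)+h(Y_1|S)-h(Z_2)-h(bX_2+\sqrt\tau Z),
$$
while $I(X_2;Y_2)=h(Y_2)-h(S)$.

We have
$$
Y_1=S/a+(ac-1/a)Z_2+bX_2+\sqrt\tau Z,\qquad\beta P_2+\tau=c(1-\alpha c).
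$$
The minimum mean square error per coordinate in estimating $Y_1$ from $S$ is therefore at most
$$
\frac{(1-\alpha c)^2k_n}{1+\alpha k_n}+c(1-\alpha c)=\frac{(1-\alpha c)(c+k_n)}{1+\alpha k_n}.
$$
Add the two information expressions, and bound $h(Y_1|S)$ and $h(Y_2)$ by Gaussian entropies. This gives
$$
\frac{I(X_1;Y_1)+I(X_2;Y_2)}n\le r(k_n)+\delta_n,\tag{17}
$$
where
$$
\delta_n=\frac12\log\big(2\pi e(\beta P_2+\tau)\big)-\frac{h(bX_2+\sqrt\tau Z)}n.
$$

*Step 2: $k\le K$.* Put $v_n=1+\alpha\min(k_n,K)$. Apply Proposition 7 with
$$
X=S/\sqrt{v_n},\qquad Y=X_2/\sqrt{v_n},\qquad L=P_2/v_n\ge7.
$$
Its deficit is $\Gamma_n=r_2(\min(k_n,K))-I(X_2;Y_2)/n$. By (12) and Fano's inequality,
$$
\frac7{16}\Big(1-\frac{1+\alpha\min(k,K)}{1+\alpha k}\Big)\le\limsup_n\Gamma_n\le r_2(\min(k,K))-r_2(K).\tag{18}
$$
If $k>K$, the left side is positive and the right side is zero. Hence $k\le K$.

If $b=0$, then $\delta_n=0$. In that case (17) gives $R_1+R_2\le r(k)\le r(K)$, as required.

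*Step 3: the case $b\ne0$.* The last condition in $\mathrm H(K)$ now forces $P_2>7v$, so $L>7$. Apply (13) with $M=\tau/(\beta v_n)>1$. By scaling, its left side is $\delta_n$. With $v_*=1+\alpha k\le v$, inequality (18) yields
$$
\limsup_n\delta_n\le\Lambda\,\big(r_2(k)-r_2(K)\big),\qquad
\Lambda=\frac{\beta P_2(P_2+v_*)}{(P_2-7v_*)(\tau-\beta v_*)}.
$$
For $s\in[k,K]$, formula (16) and $\mathrm H(K)$ give
$$
\frac{-\Lambda r_2'(s)}{r'(s)}
=\frac{\Lambda\alpha P_2(c+s)}{(1-\alpha c)(1+\alpha s+P_2)}
\le\frac{\alpha\beta P_2^2(c+K)}{(1-\alpha c)(P_2-7v)(\tau-\beta v)}\le1.
$$
Integrating over $[k,K]$ shows that $\limsup\delta_n\le r(K)-r(k)$. Now (17) gives $R_1+R_2\le r(K)$. ∎

### Proof of Theorem 3

Every achievable pair satisfies $R_i\le C(P_i)$. The function $r_2$ decreases continuously from $C(P_2)$ to $r_2(P_1)$.

**Part 1, $b=0$.** Here $\mathrm H(K)$ says exactly that $r_2(K)\ge\frac12\log8$. The achievability argument gives $\mathcal R\subseteq\mathcal C$ without using this condition.

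Let $(R_1,R_2)\in\mathcal C$. If $R_2\le r_2(P_1)$, the pair lies in $\mathcal R$, because $r_1(P_1)=C(P_1)$. Otherwise $R_2=r_2(K)$ for some $K$. If $R_2\ge\frac12\log8$, Theorem 2 gives $R_1\le r_1(K)$. When $P_2\ge7(1+a^2P_1)$, these two cases cover all of $\mathcal C$.

**Part 1, $|ab|\ge1$.** We have $I(X_1;Y_1)\le I(X_1;X_1+Z_1)$, so the converse for $b=0$ still applies.

For achievability, use the codebooks and rates of the case $b=0$. In this part $\mathcal R$ denotes that same Z-channel region, with $c=1$. If $|ab|=1$, then $aY_1=aX_1\pm X_2+aZ_1$ has less noise than $Y_2$. Receiver 1 can therefore decode the common codeword, then $X_2$, and then the private codeword. So the three rates lie in its Gaussian multiple-access region. That region only grows with $|b|$.

**Part 2.** The two boundary curves meet at
$$
(R_1^*,R_2^*)=\Big(C\Big(\frac{P_1}{1+b^2P_2}\Big),\,C\Big(\frac{P_2}{1+a^2P_1}\Big)\Big).
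$$
By Theorem 2, both regions are achievable, and an achievable pair with $R_2\ge R_2^*$ lies in $\mathcal R$. By symmetry, an achievable pair with $R_1\ge R_1^*$ lies in $\mathcal R'$. Every other pair is dominated by $(R_1^*,R_2^*)$.

It remains to check the sufficient conditions. After division by $P_2$, the last inequality of $\mathrm H(P_1)$ reads
$$
(a^2P_1)(b^2P_2)\Big(1+\frac c{P_1}\Big)\le(1-a^2c)\Big(1-\frac{7v}{P_2}\Big)(1-a^2c^2-b^2v).\tag{19}
$$
Under the stated numerical bounds, $a^2,b^2\le1/32$ and $c,v\le3/2$. The left side of (19) is then at most $35/128<0.28$. The three factors on the right are at least $61/64$, $11/32$ and $113/128$, and their product exceeds $0.28$.

If instead the interference powers are fixed and $P_1,P_2\to\infty$, the left side of (19) tends to their product, and each factor on the right tends to $1$. The same checks apply to $\mathrm H'(P_2)$. ∎

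**Note on the statement of Theorem 3(1).** In the mixed case $|ab|\ge1$, receiver 1 removes $X_2$ completely. The region $\mathcal R$ in that part is accordingly evaluated with $c=1$, as in the proof.
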